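# Stable cavitation at a rigid wall for the compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the compressible Euler equations for an ideal gas with $1<\gamma<3$, with vorticity and entropy, in dimension $d\ge2$ and with the slip boundary condition. In every smooth non-convex domain with compact boundary, we find an open set of smooth data, with density bounded below, whose first singularity is the formation of vacuum. We also continue the solution uniquely past that time: the gas leaves the wall and a cavity opens, bounded by a sheet of freely streaming particles. No symmetry is assumed. When $\gamma<2$, the densities of mass, momentum and energy remain $C^1$ throughout, so hyperbolicity degenerates without blowup of the conserved variables or their first derivatives. The proof uses the pressure and the particle labels as coordinates.

**Keywords:** cavitation, compressible Euler equations, degenerate hyperbolic, vacuum

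**Mathematics Subject Classification:** 35Q31; 35L80, 35R35, 76N10

## 1. Introduction

Speck [Sp] proved that the wave speed in $-\partial_t^2\Psi+(1+\Psi)^P\Delta\Psi=0$, $P=1,2$, vanishes in finite time for an open set of data. He offered this equation as a model for physical systems such as the compressible Euler equations, and he asked whether solutions continue past the degeneracy. For an ideal gas, vanishing of the wave speed at bounded entropy means vacuum. The corresponding questions are therefore whether a smooth flow of positive density can create vacuum in a stable way, and what happens afterwards. We answer both for flows along a fixed smooth wall.

### 1.1. Statement of the equations and summary of the main results

Let $d\ge2$, $1<\gamma<3$ and $\alpha=(\gamma-1)/2\in(0,1)$. The pressure is $p=\gamma^{-1}\rho^\gamma e^S$. We use the unknowns
$$\sigma=\alpha^{-1}(\gamma p)^{\alpha/\gamma},\qquad u,\qquad b=e^{S/(2\gamma)}.$$
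The density is $\rho=b^{-2}(\alpha\sigma)^{1/\alpha}$, the sound speed is $c=\alpha b\sigma$, and the energy density is $E=\frac12\rho|u|^2+p/(\gamma-1)$. With $D=\partial_t+u\cdot\nabla$, the equations are
$$D\sigma+\alpha\sigma\operatorname{div}u=0,\qquad Du+\alpha b^2\sigma\nabla\sigma=0,\qquad Db=0. \tag{1.1}$$

They are posed in a smooth domain $\Omega\subset\mathbb R^d$ with compact boundary, which may be bounded or exterior. Let $r$ be the distance to the wall $\partial\Omega$ and let $n=\nabla r$. We impose $u\cdot n=0$ on the wall. For tangent vectors $v$, set $\mathrm{II}(v)=\nabla^2r(v,v)$. This is positive on the surface of a ball-shaped obstacle, and it is positive for some $v$ whenever $\Omega$ is not convex. The boundary condition gives $n\cdot Du=-\mathrm{II}(u)$.

The precise statement of the following is Theorem 4.2.

> **Summary of the main results.** Let $\mathring v$ be a velocity field tangent to the wall, with $g:=\mathrm{II}(\mathring v)\ge0$ and $g\not\equiv0$. For small $\epsilon$ there is an open set of smooth data, with velocity $\mathring v+O(\epsilon)$, sound speed comparable to $\epsilon$, and sound speed approximately $\epsilon\mathring c$ on the wall, for which the following hold.
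>
> 1. The solution is smooth with positive density until a time $T_\star\approx\epsilon\min_{\partial\Omega}\mathring c/(\alpha g)$. Its minimum density vanishes like $(T_\star-t)^{2/(\gamma-1)}$.
> 2. The solution continues uniquely past $T_\star$, up to any prescribed multiple of $\epsilon$. Wall particles take off along straight lines, and an open vacuum region forms beneath them.
> 3. The divergence of $u$ blows up at take-off, while the vorticity and the entropy gradient stay bounded. If $\gamma<2$, then $(\rho,\rho u,E)$ is $C^1$ on the whole spacetime slab, including the cavity.

### 1.2. Paper outline

Section 2 describes the data, reduces the problem to perturbations of planar waves, and states the bootstrap assumptions. Section 3 contains the a priori estimates. Section 4 proves the main results.

### 1.3. Initial remarks on the main results

Outside a strictly convex obstacle, every tangent field that does not vanish identically on the wall is an admissible $\mathring v$. Every non-convex domain carries admissible fields. Isentropic flow is included, and so is the shallow water system ($d=\gamma=2$), for which the cavity is a dry patch.

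The wall is essential. We do not decide whether smooth flows in $\mathbb R^2$ or $\mathbb R^3$ can form vacuum in the interior. Uniqueness is proved among continuous solutions that are smooth where the density is positive, and not among all entropy solutions.

### 1.4. Comparison with earlier work

In one dimension, classical solutions on the line do not reach vacuum in finite time; see Chen [Ch] for sharp bounds. An accelerating piston can, however, outrun the gas [CF]. That explicit simple wave is our model, with centrifugal force in the role of the piston's acceleration.

For *steady two-dimensional* supersonic flow, vacuum on a convex wall is known from work of Chen–Qu [CQ], Wang–Xin [WX] and Lai [La]. Those problems have two independent variables and are solved by characteristics. Jenssen–Johnson [JJ] study, in part numerically, radial self-similar flows in which the sound speed vanishes at a single point and instant.

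Multi-dimensional centered rarefaction waves were constructed by Alinhac [Al], and Jia–Luo [JL] have treated fans that reach vacuum. The data in these works are discontinuous. In the theory of physical vacuum [CS, JM], the vacuum is present initially. Singularities known to arise from smooth data of positive density include shocks [C, LS, BSV] and implosions [MRRS, CSV].

To our knowledge, the present result is the first stable formation of vacuum from smooth positive data for the multi-dimensional Euler equations, and the first construction without symmetry of the cavity that follows.

### 1.5. Brief overview of the analysis

Follow a wall particle and zoom in at time scale $\epsilon$ and length scale $\epsilon^2$. The wall then looks like an accelerating flat piston, so the task is to prove that the piston solution is stable through cavitation.

The pressure decreases along particle paths, so we can use it, together with the particle labels, as a coordinate. In one dimension this choice goes back to Martin [Ma]. It sends the unknown take-off set and the unknown vacuum boundary to infinity in a fixed domain. We take the gradient of the solution as the unknown, so the change of coordinates loses no derivatives.

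Commuting with the material derivative produces a term of favorable sign. It plays the role of the friction term in [Sp] and resembles the red-shift estimate of [DR]. As a result, high-order energies grow at a rate independent of their order. Following the strategy of [FRS], we interpolate to make this growth arbitrarily slow at low order. The tangential terms carry a factor of the sound speed that absorbs it, and the remaining equations are damped transport equations.

### 1.6. Notation and standard local theory

We write $x=(x',x_d)$, and the index $i$ runs over $1,\dots,d-1$. We also allow moving walls $x_d=\phi(t,x')$, with the gas above; the slip condition then says that $D$ is tangent to the wall. Data are *compatible* if they satisfy the compatibility conditions of all orders.

A function $\varphi$ is *temporal* if $D\varphi>c|\nabla\varphi|$. A compact set is *determinate* if, near each of its points, it is cut out of the closed fluid region to the future of the initial time by finitely many inequalities $\varphi\le0$ with $\varphi$ temporal.

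We use the local theory of symmetric hyperbolic systems with a characteristic boundary [Sc, Gu, Se] in the following form, localized by finite speed of propagation. It concerns smooth solutions with $\sigma,b>0$.

* **(L1)** Two solutions with the same data agree on any set that is determinate for one of them.
* **(L2)** A solution that is smooth up to a compact piece of a level set of a temporal function extends smoothly across it. This statement is local, so it also applies on a manifold immersed in spacetime.
* **(L3)** Let $U$ be a solution defined near a determinate set. If walls and compatible data converge in $C^\infty_{\rm loc}$ to those of $U$, then they eventually launch solutions near that set. These converge to $U$ in $C^\infty$ once the walls are flattened.

A *flow with vacuum* is a continuous weak solution $(\rho,\rho u,E)$ of the conservation laws such that $\sigma\ge0$ is continuous, the conserved variables vanish where $\sigma=0$, and $(\sigma,u,b)$ is a smooth solution with the slip condition on the *gas region* $\{\sigma>0\}$.

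Statement (L1) extends to these flows, provided the determinate set lies in the gas region of the flow for which it is determinate. Indeed, if the two flows agree on that set up to some time, then by continuity the second has $\sigma>0$ at that time. It is therefore smooth a little longer, and (L1) applies again.

## 2. Assumptions on the initial data and bootstrap assumptions

### 2.1. Assumptions on the data

Fix smooth $\mathring c>0$, $\mathring b>0$ and $\mathring v$ on $\overline\Omega$, constant outside a bounded set. Assume that on $\partial\Omega$
$$\mathring v\cdot n=0,\qquad g:=\mathrm{II}(\mathring v)\ge0,\qquad g\not\equiv0.$$
For $z\in\partial\Omega$ set
$$\tau(z)=\frac{\mathring c(z)}{\alpha g(z)}\in(0,\infty].$$

Compatibility requires a thin boundary layer. Let $\chi$ be smooth and nondecreasing on $[0,\infty)$, equal to the identity near $0$, and eventually constant. Define $\psi(z,s)\ge0$ by
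$$\tfrac\gamma2\psi^2+\mathring c(z)\psi=g(z)\chi(s).$$
Taking $\sup\chi$ small makes $\psi$ as small as we like. Let $\pi$ be the nearest-point projection to the wall, and let $\zeta$ be a cutoff equal to $1$ near $0$, with small support. Put $\Psi_\epsilon=\zeta(r)\psi(\pi(x),r/\epsilon^2)$ and
$$c_\epsilon=\epsilon(\mathring c+\alpha\Psi_\epsilon),\qquad u_\epsilon=\mathring v+\epsilon\Psi_\epsilon n,\qquad b_\epsilon=\mathring b .$$

**Definition 2.1.** $\mathcal O(\epsilon,k,\delta_0)$ is the set of smooth compatible data satisfying
$$\sum_{l\le k}\epsilon^{2l}\sup_\Omega\Big|\nabla^l\Big(\frac{c-c_\epsilon}\epsilon,\frac{u-u_\epsilon}\epsilon,b-b_\epsilon\Big)\Big|<\delta_0 .$$
It is open among compatible data in the $C^k$ topology.

### 2.2. Rescaling and planar waves

For $x_0\in\overline\Omega$, the substitution
$$t=\epsilon\hat t,\quad x=x_0+t\mathring v(x_0)+\epsilon^2\hat x,\quad u=\mathring v(x_0)+\epsilon\hat u,\quad \sigma=\frac{\epsilon\hat\sigma}{\mathring b(x_0)},\quad b=\mathring b(x_0)\hat b \tag{2.1}$$
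preserves (1.1). Take $x_0=z\in\partial\Omega$, rotate so that $n(z)=e_d$, and drop the hats. Locally in $z$, the rescaled wall and the rescaled $(c_\epsilon,u_\epsilon,b_\epsilon)$ depend smoothly on $(z,\epsilon)$ up to $\epsilon=0$. With $g=g(z)$ and $Z=\mathring c(z)/\alpha$, their limits are the wall $x_d=-\frac12gt^2$ and the data
$$\sigma=Z+\psi(z,x_d),\qquad u=\psi(z,x_d)e_d,\qquad b=1.$$

The corresponding solution is a simple wave, which we call the *planar wave* at $z$. It has $u=(\sigma-Z)e_d$, and $\sigma$ is constant along lines of speed $(1+\alpha)\sigma-Z$. The lines issuing from $t=0$ do not cross, because $\psi$ is nondecreasing in $s$.

If $g=0$, the wave is constant. If $g>0$, then below and near the line through the origin, $w=\sigma-Z$ is given by
$$gx_d=\tfrac\gamma2w^2+\alpha Zw+gt\,(\alpha Z+(1+\alpha)w).$$
For $-Z<w\le0$, this line leaves the wall at time $-w/g$. The planar wave is thus smooth where $\sigma>0$, and vacuum first appears at time $Z/g=\tau(z)$. Fix $K$ such that $|u|+c\le K-2$ for all planar waves.

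When $g>0$, we normalize by the symmetry
$$(t,x,u,\sigma)\mapsto\Big(t-\tau,\ \frac{x+(Zt-Z^2/2g)e_d}g,\ \frac{u+Ze_d}g,\ \frac\sigma g\Big).$$
The wall becomes $x_d=-t^2/2$, and the part $\sigma\le\tau$ of the wave becomes the *model*
$$u=\sigma e_d,\qquad b=1,\qquad x_d=(1+\alpha)\sigma t+\tfrac\gamma2\sigma^2,\qquad \sigma>0,\quad\sigma\ge-t. \tag{2.2}$$
For $t>0$, its cavity is $-t^2/2\le x_d\le0$.

### 2.3. Existence of data

**Lemma 2.2.** For any $k$ and $\delta_0>0$, the set $\mathcal O(\epsilon,k,\delta_0)$ is nonempty for all small $\epsilon$.

*Proof.* The compatibility conditions are $\mathcal C_l:=D^l(u\cdot n)|_{\partial\Omega}=0$ for $l\ge0$, with material derivatives computed from (1.1). For $(c_\epsilon,u_\epsilon,b_\epsilon)$ we have $\mathcal C_0=0$.

The expression $\mathcal C_l$ involves derivatives of order at most $l$. The only term with $l$ normal derivatives is $(-c)^l\partial_r^l(u\cdot n)$ for even $l$, and $(-c)^lb\,\partial_r^l\sigma$ for odd $l$. For $l\ge1$, add
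$$\epsilon f_l(\pi(x))\,s^l\zeta(s)/l!,\qquad s=r/\epsilon^2,$$
to both $u\cdot n$ and $b\sigma$. This leaves $\mathcal C_0,\dots,\mathcal C_{l-1}$ unchanged and changes $\epsilon^{l-1}\mathcal C_l$ by $(-\mathring c)^lf_l$.

The function $\epsilon^{l-1}\mathcal C_l(z)$ is the compatibility expression in the frame (2.1) at $z$. It is therefore smooth in $(z,\epsilon)$ up to $\epsilon=0$. It vanishes at $\epsilon=0$, since the planar wave is a smooth solution. By induction we can impose $\mathcal C_1=\dots=\mathcal C_k=0$ with $f_l=O(\epsilon)$ in $C^\infty(\partial\Omega)$.

For $l>k$, make the same corrections with rapidly shrinking cutoffs, as in Borel's lemma. Their sum is smooth and arbitrarily small in $C^k$. ∎

### 2.4. The local problem and its coordinates

Fix a planar wave, a time $T_0$, a radius $R>KT_0$, and the cone
$$\mathcal K=\{0\le t\le T_0,\ |x|\le R-Kt\},$$
always intersected with the closed fluid region. The *local problem* concerns a sequence, indexed by $j$, of walls $\phi$ and compatible data converging in $C^\infty_{\rm loc}$ to those of the planar wave. We usually suppress $j$.

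If $\tau>T_0$, then (L3) solves the local problem. Until Section 4 we assume $\tau\le T_0$ and use the normalization (2.2). The cone then ends at time $T_2=T_0-\tau\ge0$.

Label each particle by its initial tangential position $a=x'$ and by the initial mass $m=\int_\phi^{x_d}\rho\,dx_d$ beneath it. Then $\rho\det(\partial x/\partial(a,m))=1$. Also $b=b_0(a,m)$, where $b_0\to1$ in $C^\infty_{\rm loc}$. Define
$$\mu=\alpha\sigma+(1+\alpha)\,m\,(\alpha\sigma)^{-1-1/\alpha},\qquad e^{-\lambda}=\alpha\sigma,\qquad e^{\nu}=\frac\mu{\alpha\sigma}.$$
Thus $\mu=e^{\nu-\lambda}$ and $(1+\alpha)m=(e^\nu-1)e^{-\gamma\lambda/\alpha}$. The wall is $\nu=0$, and vacuum is $\lambda=\infty$.

We use $(\lambda,\nu,a)$ as coordinates, and $\partial$ denotes a derivative in them. In the model,
$$m=(\alpha\sigma)^{1+1/\alpha}(t+\sigma),\qquad \mu=(1+\alpha)t+\gamma\sigma=1/\partial_d\sigma.$$
We write $\bar t,\bar x,\bar u$ for the model values of $t,x,u$ as functions of $(\lambda,\nu,a)$.

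Set
$$M_{kl}=\mu\,\partial_{x_k}u_l,\qquad P=\operatorname{tr}M,\qquad q=\mu\nabla\sigma,$$
$$F_i=\frac{\partial x}{\partial a_i}\Big|_{t,m},\qquad F_d=(\alpha\sigma)^{1/\alpha}\frac{\partial x}{\partial m}\Big|_{t,a}.$$
We write $M(v,w)=M_{kl}v_kw_l$. The frame $F$ has determinant $b^2$, and its dual frame is $\theta^i=\nabla a_i$, $\theta^d=(\alpha\sigma)^{-1/\alpha}\nabla m$. Our unknown is the deviation from the model,
$$W=(M-e_d\otimes e_d,\ q-e_d,\ F-I,\ t-\bar t,\ x-\bar x,\ u-\bar u).$$

The vector field
$$\mathsf B=\alpha\partial_\lambda+\gamma(1-e^{-\nu})\partial_\nu$$
annihilates $a$ and $m$. Since $D\lambda=\alpha\operatorname{div}u$, the chain rule gives
$$\widetilde D:=\mu D=P\,\mathsf B,\qquad \widetilde\nabla:=\alpha\sigma\mu\nabla=-q\,\mathsf B+(1+\alpha)\theta^d\partial_\nu+\alpha\sigma\mu\sum_i\theta^i\partial_{a_i}. \tag{2.3}$$
The coefficients here depend on $W$ but not on its derivatives. We also have
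$$F_i\cdot\nabla=\partial_{a_i}-(\partial_{a_i}t)D,\qquad [\mathsf B,\partial_\nu]=-\gamma e^{-\nu}\partial_\nu . \tag{2.4}$$
In the model, $\mu(D\pm c\,\partial_{x_d})$ equals $\mathsf L_\pm$, where
$$\mathsf L_+=(1+\alpha)\partial_\nu,\qquad \mathsf L_-=2\alpha\partial_\lambda+(1+3\alpha-2\gamma e^{-\nu})\partial_\nu .$$

### 2.5. Bootstrap assumptions

Let $\mu_1=2(T_2+2)$. Let $R_1$ be so large that, for the planar wave, the particles in $\mathcal K$ have $|a|,m\le R_1-1$. For a large constant $\lambda_0$ and for $1\le\Lambda\le\infty$, set
$$\Theta=\lambda+\tfrac\alpha2\nu-\lambda_0,\qquad \mathcal D_\Lambda=\{\nu\ge0,\ \mu\le\mu_1,\ 0\le\Theta\le\Lambda,\ |a|\le R_1+e^{-\Theta/2}\}.$$
On $\mathcal D_\infty$ we have $\nu\le\lambda+\log\mu_1$, and hence
$$\lambda\ge\tfrac23(\Theta+\lambda_0)-C(\mu_1). \tag{2.5}$$
For large $\lambda_0$, therefore, $\sigma$ is small on $\mathcal D_\infty$ and $\bar t\ge T_2+1$ on the face $\mu=\mu_1$.

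**Lemma 2.3.** Fix $\lambda_0$ large. If $|W|$ and $|b-1|$ are small enough, then $\widetilde D\Theta-b|\widetilde\nabla\Theta|\ge\alpha/4$. Moreover, $\log\mu$ and $|a|-e^{-\Theta/2}$ are temporal on the faces of $\mathcal D_\Lambda$ that they define.

*Proof.* In the model, a function $\varphi(\lambda,\nu)$ satisfies $\widetilde D\varphi-|\widetilde\nabla\varphi|=\min_\pm\mathsf L_\pm\varphi$. We have $\mathsf L_\pm\Theta\ge\alpha/2$. We also have $\mathsf L_\pm\log\mu\ge1+\alpha-2\gamma e^{-\nu}\ge1$ on $\mu=\mu_1$, where $\nu$ is large. By (2.3), these bounds persist with half the constants under small perturbations. Finally, $Da=0$, and by (2.5), $|\widetilde\nabla a|\le C\mu_1e^{-\lambda}$ is much smaller than $e^{-\Theta/2}$. ∎

For the planar wave, take a large cone extending to time $\mu_1+1$, and remove the cavity and the part of the model where $\Theta>2$. For large $\lambda_0$, what remains is determinate and has $\sigma$ bounded below. By (L3), for large $j$ we obtain a solution near this set, which we call the *outer solution*. On the part corresponding to $\mathcal D_1$, the functions $(\lambda,\nu,a)$ are coordinates for it, and $W\to0$ in $C^\infty(\mathcal D_1)$.

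**Bootstrap assumptions.** For some finite $\Lambda\ge1$, there are a smooth immersion $(t,x)$ of $\mathcal D_\Lambda$ into spacetime, taking $\nu=0$ to the wall, and a smooth solution along it. The solution has coordinates $(\lambda,\nu,a)$, agrees with the outer solution on $\mathcal D_1$, and satisfies
$$\|W\|_{C^1(\mathcal D_\Lambda)}\le\kappa. \tag{2.6}$$
Injectivity of the immersion will be proved at the end.

## 3. A priori estimates

### 3.1. Conventions for constants

The domain $\mathcal D_\infty$ is now fixed. We choose, in this order, a weight exponent $A$, a large integer $N$, the small constant $\kappa$, and then $j$ large. Constants $C_0$ are independent of $A$ and $N$, while constants $C$ may depend on both. Unless we say otherwise, no constant depends on $\kappa$, $j$ or $\Lambda$.

The symbol $\mathcal R$ denotes a function of $(\lambda,\nu,a,W)$ all of whose derivatives are bounded, uniformly in $j$, on $\mathcal D_\infty$ times a fixed neighborhood of $W=0$. We write $\mathcal R_0$ if, in addition, its value at $W=0$ tends to zero in every $C^k(\mathcal D_\infty)$ as $j\to\infty$.

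For example, $\sigma$, $\mu$, $e^{-\nu}$, $b$, $t$, $x$, $u$, the derivatives of $\phi$, and the coefficients in (2.3) are of class $\mathcal R$. So are the $\widetilde D$ and $\widetilde\nabla$ derivatives of $\log\sigma$, $\log\mu$, $b$, $t$, $x$, $u$, because
$$\widetilde Du=-\alpha b^2\sigma q,\qquad \widetilde\nabla u=\alpha\sigma M.$$

We let $\delta=\delta_j\to0$ bound the $C^{N+1}$ norms of $W$ on $\mathcal D_1$ and of the values at $W=0$ of the finitely many $\mathcal R_0$ that occur. We assume $\delta\le\kappa$.

### 3.2. Energy estimates

Put $\mathsf N=(1+\alpha)\partial_\nu-\mathsf B$. For triples $(f,h',h_d)\in\mathbb R\times\mathbb R^{d-1}\times\mathbb R$, define
$$\mathcal P_0(f,h',h_d)=\big(\mathsf Bf+\mathsf Nh_d+\alpha\sigma\mu\operatorname{div}_ah',\ \ \mathsf Bh'+\alpha\sigma\mu\nabla_af,\ \ \mathsf Bh_d+\mathsf Nf\big).$$

**Lemma 3.1 (The system for $W$).** There are unknowns $\mathbf W=(V,Y)$ such that each of $W$, $\mathbf W$ is an $\mathcal R_0$ function of the other. The unknown $V$ consists of $d$ triples with $h_d=0$ on $\nu=0$, and
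$$\mathcal PV=\mathcal R_0,\qquad \mathsf BY=\mathcal R_0, \tag{3.1}$$
$$\partial_\nu V=H_1\mathsf BV+H_2\partial_a\mathbf W+\mathcal R_0\,\partial\mathbf W+\mathcal R_0 . \tag{3.2}$$
Here $\mathcal P=\mathcal P_0+\mathcal R_0\partial$, and $H_1,H_2$ are functions of $(\lambda,\nu)$ of class $\mathcal R$.

There is a matrix $\mathsf S=I+\mathcal R_0$ such that $\mathsf S\mathcal P$ is symmetric. Its symbol is positive on the differentials of temporal functions, uniformly so on $d\Theta$. Its flux through $\nu=0$ vanishes when $h_d=0$.

*Proof.* Differentiate (1.1) in $x$ and multiply by $\mu^2$. This gives
$$\widetilde Dq_k+\widetilde\nabla_lM_{kl}=\mathcal R,\qquad \widetilde DM_{kl}+b^2\widetilde\nabla_lq_k=\mathcal R .$$
Equality of mixed derivatives gives
$$\widetilde\nabla_kq_l-\widetilde\nabla_lq_k=\mathcal R,\qquad \widetilde\nabla_kM_{sl}-\widetilde\nabla_sM_{kl}=\mathcal R.$$
In particular, $\varpi=M-M^T$ satisfies $\widetilde D\varpi=\mathcal R$. Also
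$$\widetilde DF_i=M(F_i,\cdot),\qquad \widetilde DF_d=M(F_d,\cdot)-PF_d.$$
Thus $Y=(\varpi,F-I,t-\bar t,x-\bar x,u-\bar u)$ satisfies $\mathsf BY=\mathcal R$.

Let $\mathbf n=(-\nabla'\phi,1)$ and $E_i=e_i+(\partial_{x_i}\phi)e_d$. Set
$$G=-\phi_{tt}-2u'\cdot\nabla'\phi_t-\nabla'^2\phi(u',u'),\qquad G_i=\partial_{x_i}\phi_t+u'\cdot\nabla'\partial_{x_i}\phi .$$
Differentiate the slip condition $\mathbf n\cdot u=\phi_t$ along $D$ and $E_i$. Since $\mu=\alpha\sigma$ on the wall, we get
$$b^2\,\mathbf n\cdot q=G,\qquad M(E_i,\mathbf n)=\mu G_i\qquad\text{on }\nu=0. \tag{3.3}$$

Consider the $d$ pairs
$$(f,h)=(P-1,\ b^2q-Ge_d),\qquad (f,h)=(E_i\cdot q,\ M(E_i,\cdot)-\mu G_ie_d).$$
Each has $\mathbf n\cdot h=0$ on the wall and satisfies
$$\widetilde Df+\widetilde\nabla\cdot h=\mathcal R,\qquad \widetilde Dh+b^2\widetilde\nabla f=\mathcal R. \tag{3.4}$$
The curl $\widetilde\nabla_kh_l-\widetilde\nabla_lh_k$ equals $\mathcal R$ for the first pair, and $E_i\cdot\widetilde\nabla\varpi_{kl}+\mathcal R$ for the others.

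Let $\Gamma h=(h',\mathbf n\cdot h)$, and let $V$ consist of the triples $(f,\Gamma h)$. Then $\mathbf W$ determines $W$. Indeed, the first pair gives $q$ and $\operatorname{tr}M$, the others give $M(E_i,\cdot)$, and $\varpi$ gives the rest of $M$. The model satisfies these identities with $\mathbf W=0$, $b=1$ and $\phi=-t^2/2$. Hence the right-hand sides of the equations for $V$, $Y$ and the curls are in fact of class $\mathcal R_0$. This proves (3.1).

In the variables $(f,\Gamma h)$, the system (3.4) is symmetrized by $\mathsf S=\operatorname{diag}(b^2,(\Gamma\Gamma^T)^{-1})$. Its characteristic values on $d\varphi$ are $\widetilde D\varphi$ and $\widetilde D\varphi\pm b|\widetilde\nabla\varphi|$, so Lemma 2.3 gives uniform positivity on $d\Theta$. On the wall, $\widetilde D\nu=0$ and $\widetilde\nabla\nu$ is parallel to $\mathbf n$. The flux there is a multiple of $f\,\mathbf n\cdot h$.

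Finally, the first and last components of $\mathcal PV=\mathcal R_0$ express $\partial_\nu h_d$ and $\partial_\nu f$. The $(d,i)$ components of the curl express $\partial_\nu h'$. Since $E_i\cdot\widetilde\nabla=\alpha\sigma\mu\partial_{a_i}+\mathcal R_0\partial$, we obtain (3.2). ∎

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathcal D_\Lambda,e^{-2A\Theta}d\lambda\,d\nu\,da)$.

**Proposition 3.2 (High-order estimates).** There is an $A$, independent of $N$, such that for each large $N$ and for $\kappa$ small enough,
$$\sum_{k\le N}\|\partial^kW\|\le C\delta .$$
Moreover, if the bootstrap assumptions hold for all $\Lambda<\Lambda_*<\infty$, then all derivatives of $W$ are bounded on $\{\Theta<\Lambda_*\}$.

*Proof.* **Step 1: the basic inequality.** Let $v$ be a triple with $h_d=0$ on the wall, and let $y$ be arbitrary. Integrate by parts. The wall contributes nothing. The faces other than $\Theta=0$ have a favorable sign by Lemma 2.3. By (2.6), the first derivatives of the coefficients are bounded by $C_0$. Hence, for $A\ge C_0$,
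$$A\big(\|v\|^2+\|y\|^2\big)\le C_0\big(\langle\mathsf S\mathcal Pv,v\rangle+\langle\mathsf By,y\rangle\big)+C_0\int_{\Theta=0}(|v|^2+|y|^2). \tag{3.5}$$

**Step 2: error terms.** For $I=(k,l,\beta)$ write $\partial^I=\partial_\nu^k\mathsf B^l\partial_a^\beta$. Order these operators lexicographically by $(|I|,k,l)$. Those with $|I|\le N$ span all derivatives of order at most $N$, with bounded coefficients. Put
$$\mathcal E=\sum_{|I|\le N}\|\partial^I\mathbf W\|,\qquad \mathcal E_I=\delta+\kappa\mathcal E+\sum_{I'<I}\|\partial^{I'}\mathbf W\| .$$
Write $\mathrm{Err}$ for any term of norm at most $C\mathcal E_I$.

The domain $\mathcal D_\Lambda$ is covered, with bounded overlap, by uniformly Lipschitz pieces of bounded diameter. On each piece the weight is comparable to a constant. We apply the Moser product and commutator inequalities on each piece and use (2.6). For $|I|\le N$ and $|I'|\le N-1$, this gives
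$$\partial^I\mathcal R_0=H\partial^I\mathbf W+\mathrm{Err},\qquad [\partial^I,\mathcal R_0\partial]\mathbf W=\mathrm{Err},\qquad \partial^{I'}(\mathcal R_0\partial\mathbf W)=\mathrm{Err}.$$
Here $H$ is the derivative of $\mathcal R_0$ with respect to $\mathbf W$ at $0$, so $|H|\le C_0$. We claim that
$$\|\partial^I\mathbf W\|\le C\mathcal E_I . \tag{3.6}$$

**Step 3: the case $k=0$.** Now $\partial^I$ is tangent to the wall. Commuting it with $\alpha\sigma\mu\partial_a$ gives terms that are earlier in the ordering.

By (2.4), $[\mathsf B,\mathsf N]=-\gamma e^{-\nu}(\mathsf N+\mathsf B)$. If $l\ge1$, let $\partial^{I'}=\mathsf B^{l-1}\partial_a^\beta$. Equation (3.1) gives
$$\mathsf N\partial^{I'}h_d=-\partial^If+\mathrm{Err},\qquad \mathsf N\partial^{I'}f=-\partial^Ih_d+\mathrm{Err}.$$
Hence each triple satisfies
$$\mathcal P\partial^IV=-l\gamma e^{-\nu}\big(\partial^If-\partial^Ih_d,\ 0,\ \partial^Ih_d-\partial^If\big)+H\partial^I\mathbf W+\mathrm{Err}.$$
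The first term on the right is the only one that grows with $l$ and is not an error. Its product with $\partial^IV$ is
$$-l\gamma e^{-\nu}(\partial^If-\partial^Ih_d)^2\le0 .$$
The factor $\mathsf S-I$ contributes only an error.

We also have $\mathsf B\partial^IY=H\partial^I\mathbf W+\mathrm{Err}$. Apply (3.5) and sum over the triples. Choose $A$ large in terms of $C_0$ alone, so as to absorb $H\partial^I\mathbf W$. This proves (3.6) for $k=0$.

**Step 4: the case $k\ge1$.** Applying $\partial_\nu^{k-1}\mathsf B^l\partial_a^\beta$ to (3.2) shows that $\partial^IV=\mathrm{Err}$. By (2.4),
$$\mathsf B\partial^IY+k\gamma e^{-\nu}\partial^IY=H\partial^I\mathbf W+\mathrm{Err}.$$
The second term on the left has a favorable sign, so (3.5) gives (3.6) with the same $A$.

Induction along the ordering now yields $\mathcal E\le C(\delta+\kappa\mathcal E)$. For small $\kappa$ we get $\mathcal E\le C\delta$. The Moser inequalities transfer this bound to $W$.

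**Step 5: higher regularity.** Here constants may depend on $j$, $\Lambda_*$ and the order. Suppose that the derivatives of order less than $N'$ are bounded in $L^2$, where $N'>N$. By Sobolev embedding, those of order at most $N'/2+1$ are bounded pointwise.

Solving (3.2) for $\partial_\nu V$ gives
$$\partial_\nu V=\mathcal R\cdot(\mathsf BV,\partial_aV,\partial Y)+\mathcal R.$$
So every derivative of $V$ of order $N'$ is a bounded combination of tangential derivatives of $V$ and derivatives of $Y$ of that order, plus terms bounded in $L^2$. The commuted equations for these quantities are linear at order $N'$, with bounded coefficients. Inequality (3.5), with a larger $A$ depending on $N'$, bounds them. ∎

### 3.3. Pointwise estimates

We write $f=o_k(w)$ if $\sum_{l\le k}|\partial^lf|\le o(1)\,w$ on $\mathcal D_\Lambda$, where $o(1)\to0$ as $j\to\infty$, uniformly in $\Lambda$. We define $O_k(w)$ similarly. Note that $\alpha\sigma\le\mu\le\mu_1$. Set
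$$\eta=(1-\alpha)/4 .$$

By Proposition 3.2 and Sobolev embedding, derivatives of $W$ of order at most $N-d-1$ are $O(\delta e^{A\Theta})$. Interpolate with (2.6) on each piece of $\mathcal D_\Lambda$. Derivatives of order at most four are then $O((\delta e^{A\Theta})^\vartheta)$, where $\vartheta=4/(N-d-1)$. By (2.5), $e^\Theta\le C\sigma^{-3/2}$. Since $A$ is independent of $N$, we can now fix $N$ so large that
$$W=o_4(\sigma^{-\eta/10}). \tag{3.7}$$
Consequently, an $\mathcal R$ function times at most ten of these derivatives is $O(\sigma^{-\eta})$. It is $o(\sigma^{-\eta})$ if at least one derivative is present. In particular, $\mathcal R_0=o_3(\sigma^{-\eta})$.

Let
$$\xi=q/|q|,\qquad Q=b|q|,\qquad L_\pm=D\pm c\,\xi\cdot\nabla .$$
By (2.3),
$$\mu L_\pm=(P\mp Q)\mathsf B\pm(1+\alpha)b(\xi\cdot\theta^d)\partial_\nu\pm c\mu\sum_i(\xi\cdot\theta^i)\partial_{a_i}=\mathsf L_\pm+O_1(\kappa)\partial . \tag{3.8}$$

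**Lemma 3.3 (Transport estimates).** Suppose that $f\to0$ in $C^\infty(\mathcal D_1)$.

(a) If $\mathsf Bf=o_k(\sigma^{1-\eta})$ or $\mathsf Bf=o_k(\mu)$, then $f=o_k(1)$.

(b) Let $L$ be $\mathsf B$, $\mu L_-$ or $\mu L_+$. Suppose that $Lf+\ell f=o_1(1)$, with $\ell\ge\eta$ and $\ell=O_1(1)$. If $L=\mu L_+$, suppose also that $f$ and its first tangential derivatives are $o(1)$ on the wall. Then $f=o_1(1)$.

*Proof.* By Lemma 2.3, backward integral curves of these fields remain in $\mathcal D_\Lambda$ until they reach $\Theta=0$, except that those of $\mu L_+$ may reach the wall first.

(a) The fields $\partial_\lambda$, $\partial_a$ and $\partial_m|_{\lambda,a}$ commute with $\mathsf B$. We have $\partial_\nu=w\,\partial_m$ with $w=e^{\nu-\gamma\lambda/\alpha}/(1+\alpha)$, and $\mathsf Bw\le0$. Moreover,
$$w^l\partial_m^l=\partial_\nu(\partial_\nu-1)\cdots(\partial_\nu-l+1).$$
So we may commute, integrate along $\mathsf B$, and multiply by $w^l$. The weights $\sigma^{1-\eta}$ and $\mu$ have bounded integrals along $\mathsf B$, since $\mathsf B\sigma=-\alpha\sigma$ and $\mathsf B\bar t=\mu$.

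(b) Integration along $L$ gives $f=o(1)$. The coefficients of $\mathsf B$ and $\mathsf L_\pm$ are constant, except for that of $\partial_\nu$, which is a nondecreasing function of $\nu$. Each first coordinate derivative $f_1$ of $f$ therefore satisfies
$$Lf_1+\ell_1f_1=O(\kappa)|\partial f|+o(1),\qquad \ell_1\ge\eta .$$
When $L=\mu L_+$, the equation itself gives $\partial_\nu f=o(1)$ on the wall. Thus $\sup|\partial f|\le C\kappa\sup|\partial f|+o(1)$, and the claim follows for small $\kappa$. ∎

**Proposition 3.4 (Improvement of the bootstrap assumptions).** We have $W=o_1(1)$.

*Proof.* **Step 1: the velocity and the tangential frame.** Let $X=x-tu$, and let $\bar X$ be its model value. Then
$$\mathsf Bu=-\alpha b^2\sigma q/P,\qquad \mathsf BX=-t\,\mathsf Bu .$$
So $\mathsf B(u-\bar u)$ and $\mathsf B(X-\bar X)$ have the form $\sigma\mathcal R_0$. Lemma 3.3(a) gives
$$u-\bar u=o_3(1),\qquad X-\bar X=o_3(1).$$
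Note that $\partial_{a_i}t$ is a derivative of $W$. By (2.4), (2.6) and (3.7),
$$\begin{aligned}
F_i&=\partial_{a_i}X+t\,\partial_{a_i}u=e_i+o_1(1),\\
M(F_i,\cdot)&=\mu\,\partial_{a_i}u+\alpha b^2\sigma q\,\partial_{a_i}t=o_1(\mu^{1-\eta}),\\
F_i\cdot q&=\alpha\sigma P\,\partial_{a_i}t .
\end{aligned} \tag{3.9}$$

**Step 2: the vorticity and the remaining frame vector.** The vorticity two-form $\omega$ satisfies $(\partial_t+\mathcal L_u)\omega=-2\alpha b\sigma\,db\wedge d\sigma$. Hence $\omega_i=\omega(F_d,F_i)$ obeys
$$\mathsf B\omega_i+\omega_i=-\frac{2\alpha b\sigma}P\Big[(\alpha\sigma)^{1/\alpha}(\partial_mb_0)\,F_i\cdot q-(\partial_{a_i}b_0)\,F_d\cdot q\Big]=o_1(1).$$
By Lemma 3.3(b), $\omega_i=o_1(1)$. It follows that
$$M(F_d,F_i)=\mu\omega_i+M(F_i,F_d)=o_1(\mu^{1-\eta}).$$
Next,
$$\mathsf B(F_d\cdot F_i)+F_d\cdot F_i=P^{-1}\big(M(F_d,F_i)+M(F_i,F_d)\big)=o_1(1),$$
so $F_d\cdot F_i=o_1(1)$. Since $\det F=b^2$, we conclude that $F=I+o_1(1)$.

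Let $\mathfrak n=\theta^d/|\theta^d|$ be the unit normal to the vectors $F_i$. We have shown that
$$M=P\,\mathfrak n\otimes\mathfrak n+o_1(\mu^{1-\eta}),\qquad \xi-\mathfrak n=\sigma\sum_i\mathcal R\,\partial_{a_i}t=o_2(\sigma^{1-\eta}). \tag{3.10}$$

We also need the divergence of $\xi$. Because $\mathfrak n$ is a unit vector parallel to $\theta^d$,
$$\widetilde\nabla\cdot\mathfrak n=\sum_i\theta^i\cdot(F_i\cdot\widetilde\nabla)\mathfrak n,\qquad F_i\cdot\widetilde\nabla=\alpha\sigma\big(\mu\partial_{a_i}-(\partial_{a_i}t)P\mathsf B\big).$$
Together with (3.7) and (3.10), this gives
$$\widetilde\nabla\cdot\xi=o_1(\sigma^{1-\eta}). \tag{3.11}$$

**Step 3: the acoustic variables.** Write $\mathsf q=b|\nabla\sigma|=Q/\mu$. From (1.1),
$$\begin{aligned}
D\operatorname{div}u+c\,\xi\cdot\nabla\mathsf q&=-\operatorname{tr}(\nabla u)^2-\alpha\mathsf q^2-\alpha\sigma\mathsf q\,\xi\cdot\nabla b-c\,\mathsf q\operatorname{div}\xi,\\
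D\mathsf q+c\,\xi\cdot\nabla\operatorname{div}u&=-\mathsf q\,(\xi\cdot\nabla u)\cdot\xi-\alpha\mathsf q\operatorname{div}u .
\end{aligned}$$
Add and subtract these equations, and use (3.10), (3.11) and $\nabla b=o_1(1)$. The result is
$$\mu^2L_\pm\Big(\frac{P\pm Q}\mu\Big)=-(P\pm Q)(P\pm\alpha Q)+o_1(\mu^{1-\eta}). \tag{3.12}$$

For the incoming wave, let $f_-=\mu^{\eta-1}(P-Q)$. Then
$$\mu L_-f_-+\ell f_-=o_1(1),\qquad \ell=P-\alpha Q-\eta\,\mu L_-\log\mu .$$
Since $\mathsf L_-\log\mu\le2$, we have $\ell\ge1-\alpha-2\eta-C\kappa\ge\eta$. This is the step that depends on $\gamma<3$ in an essential way. Lemma 3.3(b) gives
$$P-Q=o_1(\mu^{1-\eta}). \tag{3.13}$$

For the outgoing wave, (3.8) now improves to $\mu L_+=\mathsf L_++o_1(1)\partial$. In particular, $\mu L_+\log\mu=1+\alpha+o_1(1)$. By (3.12) and (3.13), $f_+=P+Q-2$ satisfies
$$\mu L_+f_++\tfrac{1+\alpha}2(2+f_+)f_+=o_1(1).$$
On the wall, (3.3) and $\xi=e_d+o_1(1)$ show that $Q-1$ and its first tangential derivatives are $o(1)$. The same then holds for $f_+$. Lemma 3.3(b) gives $f_+=o_1(1)$. Therefore $M=e_d\otimes e_d+o_1(1)$ and $q=e_d+o_1(1)$.

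**Step 4: time and position.** We have $\mathsf B(t-\bar t)=\mu(P^{-1}-1)=o_1(\mu)$, so $t-\bar t=o_1(1)$. Finally, $x=X+tu=\bar x+o_1(1)$. ∎

## 4. The main results

We first solve the local problem. The statement uses the variables in which the wall converges to $x_d=-gt^2/2$.

**Proposition 4.1 (Stability of planar waves through cavitation).** For large $j$, the local problem has a flow with vacuum on $\mathcal K$. Its gas region is a union of determinate sets, and there
$$|u|+c\le K-1,\qquad |\nabla b|+|\omega|+c|\nabla u|+c|\nabla c|\le C. \tag{4.1}$$
If $\tau>T_0$, then $\sigma\ge1/C$. If $\tau\le T_0$, there are $C^3$ functions $T(a)=\tau+o(1)$, $X_*(a)$ and $v_*(a)$ with the following properties.

1. The wall particle with label $a$ has positive density exactly for $t<T(a)$. Along it, $Dc/(n\cdot Du)\to\alpha$ and $u\to v_*(a)$ as $t\uparrow T(a)$, where $n$ is the unit normal pointing into the gas.
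2. Every particle with label $a$ has $\sigma\ge C^{-1}\min(1,T(a)-t)$.
3. The vacuum set is the closed region between the wall and the lines $x=X_*(a)+tv_*(a)$, $t\ge T(a)$. These lines lie at height $(\frac g2+o(1))(t-T(a))^2$ above the wall.

*Proof.* If $\tau>T_0$, use (L3). Otherwise we normalize as in Section 2.4.

**Existence on $\mathcal D_\infty$.** For large $j$, the bootstrap assumptions hold with $\Lambda=1$, and Proposition 3.4 improves $\kappa$ to $\kappa/2$ in (2.6). Suppose that they hold for all $\Lambda<\Lambda_*<\infty$. By Proposition 3.2, the solution is smooth up to $\Theta=\Lambda_*$. The map $(t,x)$ is still an immersion there, because (2.3) is an invertible change of frame. By Lemma 2.3 and (L2), the solution extends across this face. The labels extend by transport, and the bootstrap assumptions hold for some $\Lambda>\Lambda_*$. Hence they hold for every $\Lambda$.

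**Limits at vacuum.** Contracting (2.3) with $F_d$ gives
$$(1+\alpha)\partial_\nu=(F_d\cdot q)\mathsf B+F_d\cdot\widetilde\nabla .$$
It follows that $\partial_\nu t>0$, and that the $\lambda$ and $\nu$ derivatives of $u$ and $X$ have the form $\sigma\mathcal R$. On the wall, $\partial_\lambda t=\sigma/P$.

Recall (3.7) and $0\le\nu\le\lambda+C$. As $\lambda\to\infty$, we find that $u\to v_*(a)$ and $X\to X_*(a)$, uniformly in $\nu$, and that $t(\lambda,0,a)\uparrow T(a)$. The convergence is in $C^3(\{|a|\le R_1\})$. In the normalized variables, Proposition 3.4 and its proof show that $T$, $v_*$ and $X_*-(a,0)$ are $o(1)$ in $C^1$. Moreover,
$$t(\lambda,\nu,a)\ge t(\lambda,0,a)\ge T(a)-C\sigma,$$
which gives assertion 2.

**The flow map.** Consider a particle with $|a|\le R_1$ and $0\le m\le R_1$. Follow it in the outer solution until it enters $\mathcal D_1$, if it does, and from then on in $\mathcal D_\infty$.

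If $m>0$, then $\mu\to\infty$ as $\sigma\to0$. Such a particle can leave $\mathcal D_\infty$ only through $\mu=\mu_1$, where $t>T_2$. So it has positive density up to time $T_2$. If $m=0$, the particle is defined for $t<T(a)$. For $t\ge T(a)$ we continue it by
$$x=X_*(a)+tv_*(a),\qquad\sigma=0.$$
The limits above show that $x$, $u$ and $\sigma$ are then continuous functions of $(t,a,m)$ up to $m=0$.

At fixed $t$, we have $\partial x/\partial a_i=e_i+o(1)$ and $\rho\,\partial x/\partial m=e_d+o(1)$ throughout. Let $m_1\le m_2$. Move first in $a$ at level $m_2$, and then in $m$. This gives
$$x(a_2,m_2)-x(a_1,m_1)=(a_2-a_1,0)+o(|a_2-a_1|)+h\,(e_d+o(1)),$$
where $h\ge0$, and $h=0$ only if $m_1=m_2$. Thus the flow map is injective.

The image of $m=0$ is a Lipschitz graph over $(t,x')$. By the choice of $R_1$ and invariance of domain, the image of $m>0$ contains the part of $\mathcal K$ above this graph.

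For $t<T(a)$, the graph coincides with the wall. Along the line with label $a$, the height $x_d-\phi(t,x')$ and its time derivative vanish at $t=T(a)$. Its second derivative is $G=1+o(1)$. This proves assertion 3, once we set $\sigma=0$ between the wall and the graph.

The conserved quantities and their fluxes are continuous and vanish on the detached part of the graph. We therefore have a weak solution. By Lemma 2.3, the sets obtained from the gas region in $\mathcal K$ by removing $\{\Theta>\Lambda\}$ are determinate, and they exhaust that region.

**Bounds and rates.** On $\mathcal D_\infty$ we have $|\nabla u|+|\nabla\sigma|\le C/\mu\le C/\sigma$, and $\nabla b$ is bounded. The components $\omega_i$ are bounded. By (3.9) and (2.6), so is
$$F_i\cdot\nabla u=\partial_{a_i}u+e^{-\nu}b^2q\,\partial_{a_i}t .$$
Hence $\omega$ is bounded. Together with the convergence of the outer solution, this proves (4.1).

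On the wall, $Dc=-\alpha bP$ and $Du=-bQ\xi$, and $\mathfrak n=n$. Thus (3.10) and (3.13) give $Dc/(n\cdot Du)\to\alpha$. ∎

**Theorem 4.2 (Stable formation and development of a cavity).** Let $d\ge2$ and $1<\gamma<3$, and let $\Omega,\mathring c,\mathring v,\mathring b,\chi$ be as in Sections 1.1 and 2.1. Let $T_1>\min\tau$ and $0<\iota<\min(1,T_1-\min\tau)$. There are $k$, $\delta_0>0$ and $\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$, the open set $\mathcal O(\epsilon,k,\delta_0)$ is nonempty. Each of its elements has density bounded below and launches a unique flow with vacuum on $[0,\epsilon T_1]\times\overline\Omega$.

For $z\in\partial\Omega$, let $T(z)$ be the first time at which the density vanishes at the particle starting from $z$. Set $T(z)=\epsilon T_1$ if there is no such time. Then the following hold.

**Formation of vacuum.** The function $T$ is continuous, and
$$|T(z)/\epsilon-\min(\tau(z),T_1)|\le\iota .$$
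Let $T_\star=\min T<\epsilon T_1$. The solution is smooth on $[0,T_\star)\times\overline\Omega$, and
$$\inf_\Omega c(t)\asymp T_\star-t,\qquad \inf_\Omega\rho(t)\asymp(T_\star-t)^{2/(\gamma-1)} .$$
At time $T_\star$, the vacuum set is a nonempty compact subset of the wall.

**Take-off.** On the open set $\{T<\epsilon T_1\}$, the time $T(z)$, the limiting position $x_*(z)$ and the limiting velocity $v_*(z)$ of the particle are $C^3$. Along the particle, as $t\uparrow T(z)$,
$$\frac c{T(z)-t}\to\alpha\,\mathrm{II}(v_*(z))>0,\qquad (T(z)-t)\operatorname{div}u\to\frac1\alpha .$$

**The cavity.** For $T_\star<t<\epsilon T_1$, the vacuum set has nonempty interior. It is the closed region between the wall and the sheet
$$\{x_*(z)+(t-T(z))v_*(z):\ T(z)\le t\}.$$
The point of the sheet with label $z$ is at a distance from the wall between $(1-\iota)$ and $(1+\iota)$ times $\frac12g(z)(t-T(z))^2$.

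**Regularity.** The velocity, vorticity and entropy gradient are bounded in the gas region. If $\gamma<2$, then $(\rho,\rho u,E)\in C^1([0,\epsilon T_1]\times\overline\Omega)$.

*Proof.* Let $T_0=T_1+1$. For $x_0\in\overline\Omega$, let $\mathcal K(x_0)$ be the cone $\mathcal K$ in the frame (2.1). If $\Phi_t$ is the flow of $\mathring v$, then
$$|\Phi_t(x_0)-x_0-t\mathring v(x_0)|\le Ct^2,\qquad r(\Phi_t(x_0))\ge r(x_0)/2$$
for small $t$. Every point $(t,x)$ with $t\le\epsilon T_0$ therefore has $|\hat x|\le CT_0^2$ in the frame of $x_0=\Phi_{-t}(x)$. Fix $R$ much larger than $CT_0^2+KT_0$.

**Solutions on the cones.** We claim that for suitable $k,\delta_0,\epsilon_0$, all data in $\mathcal O(\epsilon,k,\delta_0)$ launch a flow on every $\mathcal K(x_0)$ with the properties in Proposition 4.1. Here the constants $C$ are at most $k$, and the $o(1)$ errors are as small as required by $\iota$.

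If not, there are counterexamples with $k_j\to\infty$, $\delta_{0,j}\to0$, $\epsilon_j\to0$ and centers $x_j$. After passing to a subsequence, one of two cases occurs.

* If $r(x_j)/\epsilon_j^2\to\infty$, then the cone misses the wall. The rescaled data converge in $C^\infty_{\rm loc}$ to a constant state with $\sigma>0$ and $|u|+c\le K-2$, and (L3) applies.
* If $r(x_j)/\epsilon_j^2$ converges to a finite limit, then $x_j$ may be assumed to converge to some $z\in\partial\Omega$. Up to a translation and rotations, the rescaled walls and data converge to those of the planar wave at $z$. Proposition 4.1 applies on a larger cone.

Both cases give a contradiction, which proves the claim. Decreasing $\epsilon_0$ and using Lemma 2.2, we also ensure that the set of data is nonempty.

**Gluing and uniqueness.** If two cones meet, their centers are $O(\epsilon^2)$ apart, and so their frame velocities differ by $O(\epsilon^2)$. By (4.1), the boundary of each cone is then given by a temporal function for both flows. On the intersection, the gas region of each flow is a union of determinate sets. By the extension of (L1) in Section 1.6, the two gas regions coincide and the flows agree.

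The local flows thus define a flow with vacuum on the whole slab. Any other flow with vacuum and the same data agrees with it on its gas region, for the same reason. The difference of the two densities is then nonnegative and supported in the compact vacuum set. It vanishes by conservation of mass.

**The remaining assertions.** The statements about $T$, the cavity and the lower bound for $c$ are those of Proposition 4.1, rescaled by (2.1). The rates at take-off follow from assertion 1 of that proposition, together with
$$n\cdot Du=-\mathrm{II}(u),\qquad Dc=-\alpha c\operatorname{div}u .$$
The limit $\mathrm{II}(v_*(z))$ is positive because $v_*(z)=\mathring v(z)+O(\epsilon)$ and $g$ is bounded below where $\tau\le T_0$. Applied at a minimum point of $T$, these rates give the upper bound for $\inf c$.

Finally, (4.1) and the equations show that the first derivatives of $(\rho,\rho u,E)$ are $O(\sigma^{1/\alpha-2})$ in the gas region. If $\gamma<2$, then $1/\alpha>2$, so these derivatives tend to zero at the vacuum set. The extension by zero is therefore $C^1$. ∎
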